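\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\sing}{\mathrm{sing}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sech}{sech}
\newcommand{\divider}[1]{\medskip\noindent$\bullet\quad${\bf #1}\smallskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Soliton resolution for the 1D cubic NLS]{Soliton resolution for the 1D focusing cubic NLS in $H^s$, $s>-1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove soliton resolution for the focusing cubic NLS on $\R$, for all data in $H^s$ and all $s>-1/2$, with no weight, smallness or spectral hypothesis. Every solution converges, uniformly locally in $H^s$, to an exact multisoliton with possibly infinitely many solitons. For $L^2$ data we also find the amplitude of the radiation. A resolution with remainder tending to zero in $L^2$ holds if and only if a certain conserved measure is absolutely continuous, and we show that this can fail. The proof uses the factorization of bounded analytic functions in place of a Riemann--Hilbert problem.
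\end{abstract}

\maketitle

\section{Introduction}

This paper is about the behaviour as $t\to+\infty$ of solutions of the focusing cubic nonlinear Schr\"odinger equation\footnote{Multiplying $u$ by $\sqrt2$ gives the normalization of \cite{ckstt}. The limit $t\to-\infty$ is covered by the symmetry $u\mapsto\overline{u(-t,x)}$.}
\begin{equation}\label{nls}
iu_t+u_{xx}+2|u|^2u=0;\qquad u(0,x)=u_0(x)\in H^s(\R).
\end{equation}
Harrop-Griffiths, Killip and Vi\c san \cite{hkv} showed that for $s>-1/2$ the solution map extends from Schwartz space to a continuous map $\R\times H^s\to H^s$. This fails for $s\le-1/2$. By a solution we mean an orbit of this flow.

To each $\xi+i\eta$ in the upper half-plane $\C_+$ correspond the solitons
\begin{equation}\label{soliton}
2\eta\, e^{i\omega-2i\xi x-4i(\xi^2-\eta^2)t}\sech\bigl(2\eta(x+4\xi t-x_0)\bigr),\qquad \omega,x_0\in\R.
\end{equation}
The point $i/2$ gives the ground states $\Sigma=\{e^{i\omega}\sech(\cdot-x_0)\}$, which are orbitally stable in $H^1$ by Weinstein \cite{wein}. For $0\le s<1$, Colliander, Keel, Staffilani, Takaoka and Tao \cite{ckstt} proved that the $H^s$ norm of a solution, and its $H^s$ distance from $\Sigma$, grow at most polynomially. These losses have since been removed. Uniform $H^s$ bounds are due to Koch and Tataru \cite{kt1} and to Killip, Vi\c san and Zhang \cite{kvz}, and $L^2$ stability is due to Mizumachi and Pelinovsky \cite{mp}. Finally, Koch and Tataru \cite{kt2} proved that $N$-solitons are stable in $H^s$ for every $s>-1/2$.

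Stability does not tell us what a solution converges to. The soliton resolution conjecture predicts solitons plus decaying radiation. For \eqref{nls} this has been proved, by the method of Deift and Zhou \cite{dz}, for data in weighted spaces which obey spectral hypotheses. See Cuccagna and Pelinovsky \cite{cp} for data near a soliton, and Borghese, Jenkins and McLaughlin \cite{bjm} for data in $H^{1,1}$ with finitely many simple eigenvalues and no spectral singularities. Multiple eigenvalues are treated in \cite{wcf}, and one spectral singularity in \cite{kam}. Even Schwartz data can have infinitely many eigenvalues \cite{zhou}.

Results without weights have appeared recently for related equations. Chen \cite{chen} found the asymptotics of $L^2$ solutions of the defocusing cubic NLS, which has no solitons. Badreddine, Killip and Vi\c san \cite{bkv}, building on \cite{ggm}, found the limits along rays of $L^2$ solutions of the Benjamin--Ono equation. We know of no such result for \eqref{nls}.

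To state our results we need the reciprocal $a(z)$ of the Zakharov--Shabat transmission coefficient of $u_0$, recalled in Section \ref{jost-sec}. It is conserved, it is holomorphic and bounded by $1$ in $\C_+$, and it factors as
\begin{equation}\label{factor}
a(z)=\prod_j\Bigl(\frac{z-z_j}{z-\bar z_j}\Bigr)^{k_j}\exp\Bigl(\frac i\pi\int_\R\frac{d\mu(\xi)}{\xi-z}\Bigr).
\end{equation}
The \emph{eigenvalues} $z_j$ are distinct, have multiplicities $k_j$, and may be infinite in number. The measure $\mu$ is non-negative, and we write $d\mu=\rho\,d\xi+d\mu_\sing$, where $\rho=\log(1/|a|)$ on $\R$. A solution with $\mu=0$ is called a \emph{multisoliton}. Fix a non-zero $\chi\in C_c^\infty(\R)$ and put
$$\|f\|_{H^s_\ul}:=\sup_{y\in\R}\|\chi(\cdot-y)f\|_{H^s}.$$

\begin{theorem}\label{main}
Let $s>-1/2$, and let $u$ be the solution of \eqref{nls} with data $u_0\in H^s$.
\begin{itemize}
\item[(i)] There is a multisoliton $v\in C(\R;H^s)$, with the same eigenvalues and multiplicities as $u_0$, such that
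$$\lim_{t\to+\infty}\|u(t)-v(t)\|_{H^s_\ul}=0.$$
\item[(ii)] Let $\xi^1,\xi^2,\dots$ be the distinct real parts of the eigenvalues. There are multisolitons $v^l$, whose eigenvalues are those of $u_0$ on the line $\Re z=\xi^l$, such that $(u-v^l)(t,\cdot-4\xi^lt)\to0$ in $H^s_\loc$ and
$$\lim_{J\to\infty}\limsup_{t\to+\infty}\Bigl\|u(t)-\sum_{l\le J}v^l(t)\Bigr\|_{H^s_\ul}=0.$$
If this line carries just one eigenvalue and it is simple, then $v^l$ is a soliton \eqref{soliton}.
\item[(iii)] $\|u(t)\|_{H^s_\ul}\to0$ if and only if $u_0$ has no eigenvalues.
\end{itemize}
\end{theorem}

This covers the whole range of well-posedness. Since $u-v$ is bounded in $H^s$, it also tends to zero in every $L^p$ with $p>2$ and $H^s\subset L^p$. In particular it tends to zero uniformly when $s>1/2$. The scattering data of $v$ and $v^l$ are given explicitly by \eqref{beta}.

Theorem \ref{main} settles the fate of the solutions studied in \cite{ckstt}. If $u_0$ is close to $\Sigma$ in $H^s$, then by Rouch\'e's theorem it has a simple eigenvalue $z_1$ near $i/2$. If no other eigenvalue has real part $\Re z_1$, then along the ray $x=-4t\Re z_1$ the solution converges in $H^s_\loc$ to one soliton with fixed parameters. Otherwise it converges to the corresponding bound state $v^l$.\footnote{This alternative is unavoidable, since two-soliton breathers come arbitrarily close to $\Sigma$.}

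One would also like to describe the radiation $u-v$, with an error that tends to zero in $L^2$. Our next two results decide when this is possible.

\begin{theorem}\label{radiation}
Let $u_0\in L^2$, and let $v$ be as in Theorem \ref{main}. There is a real function $\Phi(t,x)$, which for each $t$ is constant on the members of a partition of $\R$ into intervals of length $2\sqrt t$, such that
$$u_\rad(t,x):=\Bigl(\frac{\rho(-x/4t)}{2\pi t}\Bigr)^{1/2}e^{ix^2/4t+i\Phi(t,x)}$$
obeys
\begin{equation}\label{defect}
\lim_{t\to+\infty}\|u(t)-v(t)-u_\rad(t)\|_2^2=\frac2\pi\mu_\sing(\R).
\end{equation}
If $u_\rad$ is replaced by any function of modulus $t^{-1/2}A(x/t)$ with $A\in L^2$, the lower limit of the left-hand side is at least $\frac2\pi\mu_\sing(\R)$.
\end{theorem}

\begin{theorem}\label{singular}
For every finite, compactly supported, singular measure $\mu\geq0$ there is a $u_0\in\bigcap_sH^s$ which has no eigenvalues and has this measure in \eqref{factor}.
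\end{theorem}

Thus the strong form of the conjecture holds exactly when $\mu_\sing=0$, and it is false for some smooth data. The construction in Theorem \ref{singular} resembles that of the rogue waves of infinite order \cite{blm}, which lie in $L^2$ and decay unusually slowly \cite{bm2}.

We obtain no rate of convergence. We also prove only the existence of $\Phi$. In the defocusing case Chen \cite{chen} constructs a phase from the data, and shows that the usual logarithmic phase can be wrong for unweighted data. Our arguments rely on complete integrability, unlike those of \cite{ckstt}.

The idea of the proof is as follows. At every point of spacetime the two Jost functions are analytic in $\C_+$, are bounded by $1$, and have determinant $a$. We show that, as $t\to\infty$, each of them becomes divisible by the factor of $a$ belonging to the waves on its side of that point. These two factors use up the determinant, apart from the eigenvalues which travel with the point, and this forces the limit to be a multisoliton. The hardest case is an atom of $\mu$ which travels with the point. Two Wronskians show that such an atom is shared out completely, and in equal halves.

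Several ingredients are borrowed. The splitting of $a$ at the stationary point and the model problem of Section \ref{rad-sec} are familiar from \cite{dz}. The entire fundamental matrix is central to the scattering transform of Bilman and Miller \cite{bm1}. Our first Wronskian was suggested by Shkarin's commutator argument for the Volterra operator \cite{shk}. The plan of Section \ref{rad-sec}, a blow-up at almost every velocity combined with conservation of mass, is also that of \cite{chen}.

\section{Notation}\label{notation-sec}

We write $z=\xi+i\eta$, $\langle z\rangle=1+|z|$, $\sigma_3=\diag(1,-1)$ and $b_w(z)=(z-w)/(z-\bar w)$. The Euclidean norm of a vector, matrix or tensor is $|\cdot|$, and the operator norm of a matrix is $\|\cdot\|$. Limits of holomorphic functions are locally uniform. Subsequences are not relabelled.

A \emph{Schur function} is a holomorphic $f:\C_+\to\C^d$ with $|f|\le1$. We recall some standard facts; see \cite{garnett}, \cite{horm}. As $\log|f|$ is subharmonic and non-positive,
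\begin{equation}\label{poisson}
\frac1\pi\int_\R\frac{\Im z_*-\eta}{|\xi+i\eta-z_*|^2}\log\frac1{|f(\xi+i\eta)|}\,d\xi\le\log\frac1{|f(z_*)|}\qquad(0<\eta<\Im z_*).
\end{equation}
For a scalar Schur function $f\not\equiv0$, with zeros $z_j$ of orders $k_j$, we have
$$|f(z)|=e^{-c\eta}\prod_j|b_{z_j}(z)|^{k_j}\exp\Bigl(-\frac1\pi\int\frac{\eta\,d\mu_f(\xi')}{|z-\xi'|^2}\Bigr).$$
Here $c\ge0$, and $\mu_f$ is the vague limit of $\log(1/|f(\xi+i\eta)|)\,d\xi$ as $\eta\to0$. We define a measure on $\overline{\C_+}$ by
$$\nu_f:=\frac2\pi\mu_f+4\sum_jk_j(\Im z_j)\,\delta_{z_j}.$$
Green's formula gives $\int\varphi\,d\nu_f=\frac2\pi\iint\log|f|\,\Delta(\eta\varphi)$ for $\varphi\in C_c^\infty(\overline{\C_+})$. If $f_n\to f\not\equiv0$, then $\log|f_n|\to\log|f|$ in $L^1_\loc(\C_+)$, and \eqref{poisson} controls thin strips along $\R$. Hence
\begin{equation}\label{vague}
f_n\to f\not\equiv0\quad\Longrightarrow\quad\nu_{f_n}\to\nu_f\ \hbox{ vaguely on }\overline{\C_+}.
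\end{equation}

A sequence of subharmonic functions which is bounded in $L^1_\loc$ is locally bounded above, is precompact in $L^1_\loc$, and has gradients bounded in $L^1_\loc$. Suppose that $h\ge0$ is continuous on a closed half-disc of radius $2r$ centred at $\xi\in\R$, is subharmonic inside it, and vanishes on the diameter. Then
\begin{equation}\label{barrier}
h(z)\le C_r\|h\|_{L^1}\Im z\qquad(|z-\xi|\le r).
\end{equation}
To see this, extend $h$ by zero, use the mean value inequality, and compare with harmonic measure.

Finally, let $G$ be a $2\times2$ matrix whose columns are Schur functions. Then
\begin{equation}\label{rigid}
\det G=1\hbox{ and }G(i\infty)=I\quad\Longrightarrow\quad G=I.
\end{equation}
Indeed, equality in Hadamard's inequality makes $G$ unitary everywhere, and a holomorphic unitary matrix is constant.

\section{Jost functions and conserved quantities}\label{jost-sec}

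Fix $s>-1/2$ and $-1/2<\sigma<\min(s,0)$. The Lax pair \cite{zs} of \eqref{nls} is
\begin{equation}\label{lax}
\psi_x=(-iz\sigma_3+Q)\psi,\qquad\psi_t=\bigl(-2iz^2\sigma_3+2zQ+i\sigma_3(Q_x-Q^2)\bigr)\psi,
\end{equation}
where $Q=\left(\begin{smallmatrix}0&u\\-\bar u&0\end{smallmatrix}\right)$. For Schwartz $u$ and $z\in\C_+$, the first equation has solutions $e^{-ixz}m_-$ and $e^{ixz}m_+$, with $m_-\to e_1$ as $x\to-\infty$ and $m_+\to e_2$ as $x\to+\infty$. We put $M=(m_-,m_+)$ and $a=\det M$, and write $M[u]$, $a[u]$ to show the potential. The equation gives
\begin{equation}\label{mono}
\partial_x|m_-|^2=-4\eta|m_{-,2}|^2,\qquad\partial_x|m_+|^2=4\eta|m_{+,1}|^2.
\end{equation}
So $m_\pm(x,\cdot)$ and $a$ are Schur functions, and $|a|\le|m_\pm|$.

\begin{lemma}\label{jost}
The maps $u\mapsto M(x,\cdot)$ and $u\mapsto a$ extend to $H^\sigma$, and are uniformly continuous on bounded sets. The extensions have the following properties.
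\begin{itemize}
\item[(a)] $M(x,i\kappa)\to I$ as $\kappa\to\infty$, uniformly in $x$ and on bounded sets. The vectors $m_\pm$ never vanish. The function $|m_-(x,z)|$ is continuous in $x$ and decreases from $1$ to $|a(z)|$.
\item[(b)] For each $x$ and $K$, $\int_{-K}^K\log(1/|m_\pm(x,\xi+i\eta)|)\,d\xi\to0$ as $\eta\to0$.
\item[(c)] If $u_n\rightharpoonup\phi$ in $H^\sigma$, then along a subsequence
$$M[u_n](x,z)\to M[\phi](x,z)\diag(c_-(z),c_+(z))$$
locally uniformly in $(x,z)$, where the $c_\pm$ are scalar Schur functions with $c_\pm(i\infty)=1$.
\item[(d)] If $m_-[\phi]$ and $m_-[\tilde\phi]$ are parallel for all $(x,z)$, then $\phi=\tilde\phi$.
\end{itemize}
\end{lemma}

\begin{proof}
We treat $m_-$, as $m_+$ is symmetric. For $\kappa\ge1$ let $\|f\|_{r,\kappa}=\|(4\kappa^2-\partial_x^2)^{r/2}f\|_2$. Rescaling the usual Sobolev inequalities gives
$$\|fg\|_{\sigma,\kappa}\lesssim\kappa^{-\sigma-1/2}\|f\|_{\sigma,\kappa}\|g\|_{1+\sigma,\kappa},\qquad\|g\|_\infty\lesssim\kappa^{-\sigma-1/2}\|g\|_{1+\sigma,\kappa}.$$
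Also, indicator functions of intervals are uniformly bounded multipliers for $\|\cdot\|_{\pm\sigma,\kappa}$. Suppose $\eps:=\kappa^{-\sigma-1/2}\|u\|_{H^\sigma}$ is small. By the contraction principle, the equation
\begin{equation}\label{riccati}
w'+2\kappa w=-\bar u-uw^2
\end{equation}
has a unique solution with $\|w\|_{1+\sigma,\kappa}\le c\kappa^{\sigma+1/2}$, where $c$ is a small constant. This solution is Lipschitz in $u$. It obeys $\|w\|_\infty\lesssim\eps$, and $|\int_Iuw|\lesssim\eps^2$ for every interval $I$. For Schwartz $u$ we have
\begin{equation}\label{m-formula}
m_-(x,i\kappa)=\binom1{w(x)}\exp\int_{-\infty}^xuw,\qquad a(i\kappa)=\exp\int_\R uw.
\end{equation}
By Vitali's theorem, Schur functions which converge on a ray $i[\kappa_0,\infty)$ converge on $\C_+$. This gives the extension and its uniform continuity. It also shows that $m_-\to e_1$ as $x\to-\infty$ and $m_-\to ae_1$ as $x\to+\infty$, for every $z$.

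By \eqref{mono} and a limiting argument,
$$e^{-2\eta(x-y)}|m_-(y,z)|\le|m_-(x,z)|\le|m_-(y,z)|\qquad(y<x),$$
and (a) follows. By the same inequality and \eqref{poisson}, the upper limit in (b) is at most $C_K\log(1/|m_-(y,i)|)$ for every $y<x$. Letting $y\to-\infty$ proves (b).

For (c), pass to a subsequence along which $M[u_n](0,\cdot)$ converges. For large $\kappa$ the solutions $w_n$ of \eqref{riccati} are bounded in $H^{1+\sigma}$, and so are precompact in $H^r_\loc$ for $r<1+\sigma$. We may therefore pass to the limit in \eqref{riccati}. By uniqueness $w_n\to w[\phi]$ in these spaces, and $\int_0^xu_nw_n\to\int_0^x\phi\,w[\phi]$ locally uniformly in $x$. By \eqref{m-formula}, $m_-[u_n](x,i\kappa)\to c_-(i\kappa)m_-[\phi](x,i\kappa)$, with $c_-$ independent of $x$. Since $m_-[\phi]$ never vanishes, $c_-$ continues analytically to $\C_+$, and Vitali's theorem gives convergence there. Letting $x\to-\infty$ gives $|c_-|\le1$.

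In (d) the two potentials have the same $w$. Their difference $d$ then obeys $\bar d=-dw^2$, so $\|d\|_{\sigma,\kappa}\lesssim\eps^2\|d\|_{\sigma,\kappa}$ and $d=0$.
\end{proof}

Write $\nu=\nu_a$. We use the following result of Koch and Tataru \cite[\S2]{kt1}, restated in \cite[\S1]{kt2}. For $r>-1/2$ there is a functional $\mathcal H_r$ on $H^r$, real-analytic near $0$, with $\mathcal H_r(u)=\|u\|_{H^r}^2+O(\|u\|_{H^r}^4)$ there, such that
$$\mathcal H_r(u)=\int\omega_r\,d\nu,\qquad\omega_r(z):=\int_0^1\Re\bigl(1+4(\xi+i\tau\eta)^2\bigr)^r\,d\tau.$$
For $r=0$ this is the trace formula
\begin{equation}\label{trace}
\|u\|_2^2=\nu(\overline{\C_+})=\frac2\pi\mu(\R)+4\sum_jk_j\Im z_j\qquad(u\in L^2).
\end{equation}
Put $\mathcal N(u):=\int\langle z\rangle^{2s}d\nu$.

\begin{lemma}\label{bounds}
There is a $\delta>0$ with the following property. If $u\in H^s$ and $\min(\|u\|_{H^s}^2,\mathcal N(u))\le\delta$, then $\|u\|_{H^s}^2\sim\mathcal N(u)$. Moreover, the potentials in $H^s$ with the same $a$ as $u$ form an equicontinuous set in $H^s$.
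\end{lemma}

Equicontinuity of orbits for $s<1/2$ is already in \cite{hkv}.

\begin{proof}
On a small ball of $H^s$, \eqref{m-formula} shows that $|a(i\kappa)|$ is close to $1$ for all $\kappa\ge1$. Since $|a|\le|b_{z_j}|$, taking $\kappa=\langle z_j\rangle$ shows that $\nu$ is supported in $\{\eta\le c\langle\xi\rangle\}$, with $c$ small. On that region $\omega_s$ is continuous and comparable to $\langle z\rangle^{2s}$. So $\|u\|_{H^s}^2\sim\mathcal N(u)$ on the ball.

If instead $\mathcal N(u)\le\delta$, consider $u_\tau=\tau u(\tau\,\cdot)$ for $0<\tau\le1$. This path is continuous in $H^s$ and tends to $0$ as $\tau\to0$. Since $a[u_\tau](z)=a(z/\tau)$, we have
$$\mathcal N(u_\tau)=\int\tau\langle\tau z\rangle^{2s}d\nu\le\mathcal N(u).$$
So for small $\delta$ the path cannot leave the ball.

Shrinking the ball, we may assume that $\mathcal H_s$ is uniformly convex on it. Suppose $a[u_n]=a$ and $y_n\to0$. Let $\tilde u_n=u_n(\cdot+y_n)$ and $g_n=(u_n+\tilde u_n)/2$. Then
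$$\mathcal H_s(g_n)\le\mathcal H_s(u)-c\|u_n-\tilde u_n\|_{H^s}^2.$$
On the other hand $g_n-u_n\to0$ in $H^\sigma$, so $a[g_n]\to a$. By \eqref{vague}, $\liminf\mathcal H_s(g_n)\ge\mathcal H_s(u)$. Hence $u_n-\tilde u_n\to0$ in $H^s$.
\end{proof}

Theorems \ref{main} and \ref{radiation} are invariant under the scaling $u\mapsto\tau u(\tau^2t,\tau x)$. In proving them we therefore assume that $\mathcal N(u_0)\le\delta/2$. In particular $\int\langle z\rangle^{-1}d\nu<\infty$. So the product and the integral in \eqref{factor} converge, and any factor formed from a part of them tends to $1$ at $i\infty$. Since $a(i\infty)=1$, \eqref{factor} follows.

Now let $u$ be a solution. Let $M(t,x,z)$ be the matrix of $u(t)$, and put
$$M^0=M(0,0,\cdot),\qquad\theta=xz+2tz^2.$$

\begin{lemma}\label{entire}
The function $a$ is conserved. For each $(t,x)$ there is an entire matrix function $E$, with $\det E=1$ and $E(\bar z)^*=E(z)^{-1}$, such that $Me^{-i\theta\sigma_3}=EM^0$ on $\C_+$. If $u_0\in L^2$, then $E$ solves the first equation in \eqref{lax}.
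\end{lemma}

Note that $E$ is unitary on $\R$, and that $\|E(\bar z)\|=\|E(z)\|\ge1$. Let $r_+$ and $r_-$ be the first and second rows of $\adj M^0$, so that $|r_\pm|=|m_\pm(0,0,\cdot)|$. The identity in the lemma can then be written as
\begin{equation}\label{key}
aE=e^{-i\theta}m_-r_++e^{i\theta}m_+r_-.
\end{equation}

\begin{proof}
For Schwartz solutions it is classical \cite{ft} that $Me^{-i\theta\sigma_3}$ solves both equations in \eqref{lax}. We take $E$ to be the solution of these equations which equals $I$ at the origin. By \eqref{key},
\begin{equation}\label{E-bound}
0\le\log\|E\|\le\log2+|\Im\theta|+\log(1/|a|)\quad\hbox{on }\C_+.
\end{equation}
In general, approximate $u_0$ by Schwartz data. By \eqref{E-bound}, \eqref{poisson} and symmetry, the subharmonic functions $\log\|E_n\|$ are bounded in $L^1_\loc(\C)$. So the $E_n$ form a normal family, and we pass to the limit using Lemma \ref{jost}.
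\end{proof}

Write $f\equiv_jg$ if $f-g$ vanishes to order at least $k_j$ at $z_j$. The vectors $m_\pm$ do not vanish, and $\det M\equiv_j0$. Hence $m_-\equiv_jf_jm_+$ at $(t,x)=(0,0)$, for some holomorphic germ $f_j$ with $f_j(z_j)\ne0$. We call $f_j$ the \emph{norming germ}. By Lemma \ref{entire},
\begin{equation}\label{norming}
m_-\equiv_jf_je^{2i\theta}m_+\quad\hbox{at every }(t,x).
\end{equation}

We shall use the classical $N$-solitons \cite{zs}, \cite[Part I, Chapter II]{ft}. Given distinct $\zeta_1,\dots,\zeta_N\in\C_+$ and non-zero $\lambda_1,\dots,\lambda_N\in\C$, there is a Schwartz potential with $a=\prod b_{\zeta_l}$ and $m_-(0,\zeta_l)=\lambda_lm_+(0,\zeta_l)$. For $N=1$ it generates a soliton \eqref{soliton}.

\begin{lemma}\label{multi}
Let $B=\prod b_{z_j}^{k_j}$, where $4\sum k_j\langle z_j\rangle^{2s}\Im z_j\le\delta/2$. Let $f_j$ be germs with $f_j(z_j)\ne0$. Then there is a $v_0\in H^s$ with $a[v_0]=B$ and with norming germs $f_j$.
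\end{lemma}

\begin{proof}
If the $z_j$ are simple and finite in number, take the $N$-soliton. Otherwise, for each $j\le n$ replace $z_j$ by $k_j$ distinct points $\zeta$ very near it, and take $\lambda=f_j(\zeta)$. We obtain $N$-solitons $v_n$ with $a[v_n]\to B$ and $\mathcal N(v_n)\le\delta$. By Lemma \ref{bounds}, a subsequence has a weak limit $v_0\in H^s$. By Lemma \ref{jost}(c),
$$M[v_n](0,\cdot)\to(m_-^\infty,m_+^\infty)=M[v_0](0,\cdot)\diag(c_-,c_+),\qquad B=c_-c_+a[v_0].$$
In the limit we have $m_-^\infty\equiv_jf_jm_+^\infty$. The function $B=\det(m_-^\infty-f_jm_+^\infty,m_+^\infty)$ vanishes to order exactly $k_j$ at $z_j$. Therefore $m_+^\infty(z_j)\ne0$, and then $m_-^\infty(z_j)\ne0$. So $c_\pm(z_j)\ne0$, and $a[v_0]$ has all the zeros of $B$. Thus $|a[v_0]|\le|B|$, which forces $c_\pm=1$.
\end{proof}

The last lemma of this section locates an eigenvalue in space. Here $\ord$ denotes the order of vanishing at $z_j$.

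\begin{lemma}\label{locate}
Let $u_n$ be bounded in $H^\sigma$, with $a[u_n]=a$, and let $1\le l\le k_j$. There are points $x_n$ such that every limit $(\phi,c_\pm)$ of $u_n(x_n+\cdot)$, in the sense of Lemma \ref{jost}(c), obeys
$$\ord c_-<l\le\ord c_-+\ord a[\phi].$$
\end{lemma}

\begin{proof}
Write $b=b_{z_j}$ and $a=b^{k_j}a_j$. If $f$ and $a/f$ are scalar Schur functions, then $|b|^{\ord f}|a_j|\le|f|\le|b|^{\ord f}$. Choose $z_*$ near $z_j$ with $0<|b(z_*)|^{1/2}<|a_j(z_*)|$. By Lemma \ref{jost}(a) there is an $x_n$ with $|m_-[u_n](x_n,z_*)|=|b(z_*)|^{l-1/2}$. In the limit,
$$|c_-a[\phi]|\le|b|^{l-1/2}\le|c_-|\quad\hbox{at }z_*.$$
Since $a=c_-a[\phi]c_+$, we may take $f=c_-$ and $f=c_-a[\phi]$. This gives the two inequalities.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{main-sec}

\divider{Step 0. Preliminaries; splitting the transmission coefficient.}

For $\xi_*\in[-\infty,\infty]$ we split \eqref{factor} as
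$$a=A_-B_0A_+.$$
Here $B_0$ is the Blaschke product of the eigenvalues on the line $\Re z=\xi_*$. The factor $A_-$ is formed from the eigenvalues with $\Re z_j>\xi_*$ and the measure $\mu|_{(\xi_*,\infty)}+\frac12\mu|_{\{\xi_*\}}$. The factor $A_+$ is formed from what remains. Thus $A_-$ belongs to the waves on the left of the ray $x=-4\xi_*t$. For each eigenvalue we take $\xi_*=\Re z_j$ and define the \emph{outgoing germ}
\begin{equation}\label{beta}
\beta_j:=f_jA_+/A_-\pmod{(z-z_j)^{k_j}}.
\end{equation}

Consider a sequence $(t_n,x_n)$ with $t_n\to+\infty$ and $\xi_n:=-x_n/4t_n\to\xi_*$. If $\xi_*$ is finite, put $y_n=x_n+4\xi_*t_n$. We call the sequence \emph{central} if $\xi_*$ is finite and $|y_n|\le t_n^{1/8}$ for all $n$. We call it \emph{lateral} if $\xi_*$ is infinite, or $y_n>t_n^{1/8}$ for all $n$, or $y_n<-t_n^{1/8}$ for all $n$. Every sequence with $t_n\to+\infty$ has a subsequence of one of these two kinds. Everything rests on the following lemma.

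\begin{lemma}\label{limit}
Suppose that $M(t_n,x_n,\cdot)\to M^\infty=(m_-^\infty,m_+^\infty)$. If the sequence is lateral, then $M^\infty$ is diagonal. If it is central, then
$$M^\infty=G\diag(A_-,A_+),$$
where the columns of $G$ are Schur functions, $\det G=B_0$ and $G(i\infty)=I$.
\end{lemma}

\divider{Step 1. Deduction of Theorem \ref{main} from Lemma \ref{limit}.}

Let $u$ and $\tilde u$ be solutions with $\mathcal N\le\delta$, and let $(t_n,x_n)$ be as above. Suppose that on the line $\Re z=\xi_*$ the two solutions have the same eigenvalues, multiplicities and outgoing germs. This is vacuous if $\xi_*$ is infinite. We claim that
\begin{equation}\label{compare}
(u-\tilde u)(t_n,x_n+\cdot)\to0\quad\hbox{in }H^s_\loc.
\end{equation}
By Lemma \ref{bounds} it suffices to prove that the weak limits $\phi,\tilde\phi$ along any subsequence agree. Fix $y\in\R$. Pass to a subsequence along which $(t_n,x_n+y)$ is central or lateral, and along which $M$ and $\tilde M$ converge at these points. By Lemma \ref{jost}(c),(d), it suffices to show that the first columns of $M^\infty$ and $\tilde M^\infty$ are parallel. In the lateral case this is immediate.

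In the central case write $G=(g_-,g_+)$ and $\tilde G=(\tilde g_-,\tilde g_+)$. Let $z_j$ lie on the line. Then \eqref{norming} reads $m_-/A_-\equiv_j\beta_je^{2i\theta}m_+/A_+$, and the same holds for $\tilde u$. Hence, at every $(t,x)$,
$$\frac{\tilde m_-}{\tilde A_-}\otimes\frac{m_+}{A_+}\equiv_j\frac{\tilde m_+}{\tilde A_+}\otimes\frac{m_-}{A_-}.$$
The phase has dropped out, so in the limit $\tilde g_-\otimes g_+\equiv_j\tilde g_+\otimes g_-$. This says that $\tilde G\adj G\equiv_j0$. Therefore $H:=\tilde GG^{-1}=(\tilde G\adj G)/B_0$ is bounded and holomorphic. Since $|B_0|=1$ almost everywhere on $\R$, the boundary values of $G$ and $\tilde G$ are unitary, by Hadamard's inequality. So $\|H\|\le1$, and $H=I$ by \eqref{rigid}. This proves \eqref{compare}.

By Lemma \ref{multi} there is a multisoliton $v$ with the same eigenvalues, multiplicities and outgoing germs as $u$. Then \eqref{compare}, with $\tilde u=v$, holds along every sequence. This is (i).

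Let $v^l$ be the multisoliton given by Lemma \ref{multi} for the eigenvalues on $\Re z=\xi^l$, with norming germs $\beta_j$. These are also its outgoing germs. If $\xi_*=\xi^l$, then $u-v^l\to0$ in the sense of \eqref{compare}. Comparing with the zero solution, we see that $v^l\to0$ if $\xi_*\ne\xi^l$, and that $u\to0$ if $\xi_*$ is none of the $\xi^l$. So the upper limit in (ii) is at most a constant times
$$\sup_{l>J}\sup_t\|v^l(t)\|_{H^s}\lesssim\sup_{l>J}\mathcal N(v^l)^{1/2}.$$
This tends to zero as $J\to\infty$, because $\sum_l\mathcal N(v^l)\le\mathcal N(u_0)$. This proves (ii).

If there are no eigenvalues, then $v=0$ by Lemma \ref{bounds}. If there is one, Lemma \ref{locate} applied to $u(t_n)$ produces a non-zero weak limit of translates. This proves (iii).

We now prove Lemma \ref{limit}. In Steps 2--5 the functions $m_\pm$, $E$ and $\theta$ are evaluated at $(t_n,x_n)$, and implicit constants do not depend on $n$. We write $f_\pm$ for any of the scalar Schur functions $\ell\,m_\pm^\infty\not\equiv0$, where $\ell$ is a constant unit row vector.

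\divider{Step 2. The measure away from the stationary point.}

We claim that
\begin{equation}\label{away}
\mu_{f_-}\ge\mu\hbox{ on }(\xi_*,\infty),\qquad\mu_{f_+}\ge\mu\hbox{ on }(-\infty,\xi_*).
\end{equation}
Take a half-disc of radius $2r$ whose closed diameter lies in $(\xi_*,\infty)$. We have $\Im\theta=4t_n\eta(\xi-\xi_n)$. For large $n$ this is non-negative on the half-disc, and it tends to $+\infty$ at interior points.

The function $h=\log^+\|e^{i\theta}E\|$ is subharmonic, and it vanishes on $\R$ because $E$ is unitary there. By \eqref{key}, $h\le\log(2/|a|)$ on the half-disc, and this majorant is integrable by \eqref{poisson}. So \eqref{barrier} gives $h\le C\eta$ on the half-disc of radius $r$. That is,
$$\|m_-r_++e^{2i\theta}m_+r_-\|\le|a|e^{C\eta}.$$
Letting $n\to\infty$ gives $|f_-|\,|r_+|\le|a|e^{C\eta}$. We take logarithms and let $\eta\to0$. By Lemma \ref{jost}(b) the factor $|r_+|$ contributes nothing, so $\mu_{f_-}\ge\mu$ on the smaller diameter. The second claim follows in the same way from $e^{-i\theta}E$.

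\divider{Step 3. An atom at the stationary point.}

Suppose that $\xi_*$ is finite and $\mu(\{\xi_*\})=\pi\gamma>0$. We shall find $\gamma_\pm\ge0$ such that
\begin{equation}\label{atom}
\gamma_-+\gamma_+=\gamma,\qquad\mu_{f_\pm}(\{\xi_*\})\ge\pi\gamma_\pm.
\end{equation}
In this step and the next we translate $z$ so that $\xi_*=0$, and we write $t=t_n$. Then $\theta=\theta_0+y_nz+2tz^2$, with $\theta_0$ real and $y_n=o(t)$. Write
$$a=Sa_1,\qquad S(z)=e^{-i\gamma/z},\qquad|S|=e^{-\gamma P},\qquad P(z):=\eta/|z|^2.$$
Here $a_1$ is a Schur function whose measure has no atom at $0$. We regard matrices as vectors in $\C^4$, and write \eqref{key} as
$$aE=X+Y,\qquad X=e^{-i\theta}X_0,\quad Y=e^{i\theta}Y_0,\qquad X_0=m_-r_+,\quad Y_0=m_+r_-.$$
Note that $|a|^2\le|X_0|,|Y_0|\le1$.

\divider{Step 3(a). An upper bound for a Wronskian.}

With primes denoting $z$-derivatives, put $W:=X'\otimes Y-Y'\otimes X$. Then
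\begin{align}
W&=-i\theta'(X_0\otimes Y_0+Y_0\otimes X_0)+X_0'\otimes Y_0-Y_0'\otimes X_0,\label{W1}\\
W&=(aE)'\otimes Y-Y'\otimes aE.\label{W2}
\end{align}
The first formula has no exponentials, and the second is divisible by $S$. Let $\Omega=\{|z|<1,\ \eta>1/t\}$. On the arc of $\partial\Omega$, \eqref{W1} and Cauchy's estimate give $|W|\lesssim t$, while $|S|\ge e^{-\gamma}$.

By \eqref{E-bound} and \eqref{barrier}, $\log\|E\|\lesssim t|\eta|$ for $|z|\le2$. So on the segment of $\partial\Omega$ we have
$$|E|,\ |X|,\ |Y|\lesssim1,\qquad|E'|,\ |Y'|,\ |a_1'|\lesssim t,\qquad|S'/S|\lesssim t^2.$$
Hence \eqref{W2} gives $|W/S|\lesssim t^2$ there. By the maximum principle,
\begin{equation}\label{W-upper}
|W|\lesssim t^2|S|\quad\hbox{on }\Omega.
\end{equation}

\divider{Step 3(b). Blowing up at the atom.}

Put $L=t^{1/4}$. For a Schur function $f$ define
$$[f](\zeta):=L^{-1}\log|f(\zeta/L)|,\qquad\zeta\in\C_+.$$
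Fix $z_*$ with $a(z_*)\ne0$. If $|f(z_*)|$ is bounded below, then \eqref{poisson} shows that the subharmonic function $[f]$ is bounded in $L^1_\loc(\C_+)$. Passing to a subsequence, $[m_\pm]\to h_\pm$ in $L^1_\loc$, where the $h_\pm\le0$ are subharmonic. By Lemma \ref{jost}(b), $[r_\pm]\to0$ in $L^1_\loc$. Also $[a_1]\to0$ in $L^1_\loc$, since $\mu_{a_1}(\{0\})=0$, and $[S]=-\gamma P$. So the inequality $|a|\le|m_-||m_+|$ gives $h_-+h_+\ge-\gamma P$.

For the reverse inequality, choose an orthonormal basis of $\C^4$, depending on $n$, in which all four coordinates of $X_0(z_*)$ have the same modulus. For each coordinate $g$ of $X_0$, the function $[g]$ is bounded in $L^1_\loc$. Hence so is $|\nabla[g]|=L^{-2}|g'/g|(\zeta/L)$. Since $|X_0'|/|X_0|\le\sum_g|g'/g|$, and likewise for $Y_0$, we obtain
$$\frac{|X_0'|}{|X_0|}+\frac{|Y_0'|}{|Y_0|}\le L^{5/2}\quad\hbox{at }z=\zeta/L,$$
for all $\zeta$ in any given compact set, apart from a set of measure $O(L^{-1/2})$. On the other hand,
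$$|\theta'|\ge4t\eta=4L^3\Im\zeta,\qquad|X_0\otimes Y_0+Y_0\otimes X_0|\ge|X_0||Y_0|.$$
So, off the exceptional set, \eqref{W1} and \eqref{W-upper} give $|X_0||Y_0|\le|W|\lesssim L^8|S|$. In the limit, $h_-+h_+\le-\gamma P$.

Thus $h_-+h_+=-\gamma P$ is harmonic, and so both $h_\pm$ are harmonic. Since $0\le-h_\pm\le\gamma P$, the Herglotz representation gives
$$h_\pm=-\gamma_\pm P,\qquad\gamma_\pm\ge0,\qquad\gamma_-+\gamma_+=\gamma.$$

To return to the original scale, fix $z\in\C_+$. Apply \eqref{poisson} to $m_\pm$ with $\eta=\Im\zeta/L$, keep only the range $|\Re\zeta|\le K$, and average over $1\le\Im\zeta\le2$. Letting $n\to\infty$ gives
$$\log\frac1{|m_\pm^\infty(z)|}\ge\frac{P(z)}\pi\int_1^2\int_{-K}^K\gamma_\pm P(\zeta)\,d\Re\zeta\,d\Im\zeta.$$
The right-hand side tends to $\gamma_\pm P(z)$ as $K\to\infty$. This proves \eqref{atom}.

\divider{Step 4. On central sequences the atom splits equally.}

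Suppose in addition that $|y_n|\le t^{1/8}=L^{1/2}$. Write $f^\#(z)=\overline{f(-\bar z)}$, so that $S^\#=S$. Our second Wronskian is
$$T:=X\otimes X^\#-Y\otimes Y^\#.$$
It too has two forms:
$$T=e^{-2iy_nz}X_0\otimes X_0^\#-e^{2iy_nz}Y_0\otimes Y_0^\#=aE\otimes X^\#-Y\otimes(aE)^\#.$$
The first gives $|T|\le2e^{2|y_n|}$ on the arc of $\partial\Omega$. The second gives $|T/S|\lesssim1$ on the segment. Hence $|T|\lesssim e^{2|y_n|}|S|$ on $\Omega$, and so
$$L^{-1}\log|T(\zeta/L)|\le-\gamma P(\zeta)+o(1).$$
By Step 3(b), the same rescaling of the two terms in the first form converges locally in measure, to $-2\gamma_-P$ and $-2\gamma_+P$ respectively. If $\gamma_-\ne\gamma_+$, one term dominates. The left-hand side then converges to $-2\min(\gamma_-,\gamma_+)P>-\gamma P$, a contradiction. Thus $\gamma_-=\gamma_+=\gamma/2$.

\divider{Step 5. The eigenvalues; conclusion.}

We return to the original variable $z$. The derivatives of $e^{\pm2i\theta}$ at $z_j$ of order less than $k_j$ are
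$$O\Bigl((t_n+|x_n|)^{k_j}\exp\bigl(\mp2(x_n+4t_n\Re z_j)\Im z_j\bigr)\Bigr).$$
So \eqref{norming} gives $m_-^\infty\equiv_j0$ if $\Re z_j>\xi_*$, or if $\Re z_j=\xi_*$ and $y_n>t_n^{1/8}$. It gives $m_+^\infty\equiv_j0$ if $\Re z_j<\xi_*$, or if $\Re z_j=\xi_*$ and $y_n<-t_n^{1/8}$.

Form $\hat A_\pm$ as in \eqref{factor}, from the zeros just found for $m_\pm^\infty$ and from the measures on the right-hand sides of \eqref{away} and \eqref{atom}. Then $|f_\pm|\le|\hat A_\pm|$ for every choice of $\ell$, and so $|m_\pm^\infty|\le|\hat A_\pm|$. Thus $G:=M^\infty\diag(\hat A_-,\hat A_+)^{-1}$ has Schur columns, and $G(i\infty)=I$ by Lemma \ref{jost}(a).

For a central sequence, $\hat A_\pm=A_\pm$ by Step 4, so $\det G=B_0$. For a lateral sequence, $\hat A_-\hat A_+=a$, so $G=I$ by \eqref{rigid}. This proves Lemma \ref{limit}, and with it Theorem \ref{main}.

\section{Proof of Theorem \ref{radiation}}\label{rad-sec}

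\divider{Step 0. Preliminaries; the rescaled solution.}

We take $s=0$. Let $\bar\nu$ be the image of $\nu$ under $z\mapsto\Re z$, and let $\alpha=(\rho/2\pi)^{1/2}\in L^2$. The absolutely continuous part of $\bar\nu$ is $4\alpha^2d\xi$. For $\xi_0\in\R$ define
$$q_{t,\xi_0}(y):=\sqrt t\,e^{2i\xi_0x}u(t,x),\qquad x=-4t\xi_0+\sqrt t\,y,\quad|y|<1.$$
We need three lemmas.

\begin{lemma}\label{mass}
As $t\to+\infty$, $4t|u(t,-4t\xi)|^2d\xi\to\bar\nu$ weakly as finite measures.
\end{lemma}

\begin{lemma}\label{conc}
Let $t_n\to+\infty$ and $\eps>0$. Along a subsequence there are sets $U_n$, each a union of boundedly many unit intervals, with $\|v(t_n)\|_{L^2(\R\setminus U_n)}\le\eps$.
\end{lemma}

\begin{lemma}\label{model}
For almost every $\xi_0$, every weak limit in $L^2(-1,1)$ of $q_{t_n,\xi_0}$, with $t_n\to+\infty$, has the form $\alpha(\xi_0)e^{i\omega+iy^2/4}$ with $\omega\in\R$.
\end{lemma}

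\divider{Step 1. Deduction of Theorem \ref{radiation} from the three lemmas.}

Put
$$D_t(\xi_0)=\frac12\int_{-1}^1|q_{t,\xi_0}|^2dy,\qquad\Delta_t(\xi_0)=\min_{\omega\in\R}\frac12\int_{-1}^1|q_{t,\xi_0}-\alpha(\xi_0)e^{i\omega+iy^2/4}|^2dy.$$
Then $D_t-\Delta_t=\alpha\,|\int_{-1}^1q_{t,\xi_0}e^{-iy^2/4}dy|-\alpha^2$. By Lemma \ref{model}, this tends to $\alpha^2$ along any sequence on which $D_t$ is bounded. So, almost everywhere,
$$\liminf_{t\to+\infty}\bigl(D_t-\min(1,\Delta_t)\bigr)\ge\alpha^2.$$
Let $K$ be a compact set which is null for the singular part of $\bar\nu$. The measure $4D_t\,d\xi_0$ is the measure in Lemma \ref{mass} convolved with an approximate identity. Hence
$$\limsup_{t\to+\infty}\int_KD_t\le\frac14\bar\nu(K)=\int_K\alpha^2.$$
Fatou's lemma now gives $\int_K\min(1,\Delta_t)\to0$. Such sets $K$ exhaust any interval up to a null set, so $\Delta_t\to0$ locally in measure.

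In the variable $\xi=-x/4t$, the range $|y|<1$ is the interval $I_t(\xi_0)$ with centre $\xi_0$ and length $1/(2\sqrt t)$. Also $e^{iy^2/4}$ is a constant multiple of $e^{2i\xi_0x+ix^2/4t}$. Since translation is continuous in $L^2$, it follows that
$$\tilde\Delta_t(\xi_0):=\min_{\omega\in\R}2\sqrt t\int_{I_t(\xi_0)}\bigl|\sqrt t\,u(t,-4t\xi)-\alpha(\xi)e^{4it\xi^2+i\omega}\bigr|^2d\xi$$
tends to zero locally in measure. So $\int\min(1,\tilde\Delta_t)e^{-|\xi_0|}d\xi_0\to0$. By averaging, we can choose a lattice of spacing $1/(2\sqrt t)$ on which the Riemann sum of this integral is at most the integral. For $\xi_0$ in this lattice, let $\Phi$ equal the minimizing $\omega$ on $I_t(\xi_0)$. With this choice, $\sqrt t\,(u-u_\rad)(t,-4t\xi)\to0$ locally in measure.

By Lemma \ref{conc}, $\sqrt t\,v(t,-4t\xi)\to0$ in measure. Let $e=u-v-u_\rad$. Then $\sqrt t\,|e(t,-4t\xi)|$ is bounded in $L^2$ and tends to zero locally in measure, so it tends to zero weakly. Therefore
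\begin{equation}\label{orth}
\int e\,\bar g\,dx\to0\quad\hbox{whenever }|g(t,x)|=t^{-1/2}A(x/t),\ A\in L^2.
\end{equation}
By Lemma \ref{conc} and Theorem \ref{main}(i), $\int(u-v)\bar v\,dx\to0$. So \eqref{trace} gives
$$\|u-v\|_2^2\to\|u_0\|_2^2-\|v(0)\|_2^2=\frac2\pi\mu(\R).$$
Since $\|u_\rad\|_2^2=\frac2\pi\int\rho$, \eqref{orth} with $g=u_\rad$ yields \eqref{defect}. For any other $g$ as in \eqref{orth} we have $\|u-v-g\|_2^2=\|e\|_2^2+\|u_\rad-g\|_2^2+o(1)$. This is the last assertion of the theorem.

\divider{Step 2. Proof of Lemma \ref{mass}.}

Suppose that $\xi_*\in\R$ is not an atom of $\bar\nu$, and take $x=-4\xi_*t$. Then $B_0=1$. So Lemma \ref{limit} and \eqref{rigid} give $M(t,x,\cdot)\to\diag(A_-,A_+)$. The entry $m_{-,1}(t,x,\cdot)$ is the function $a$ of the truncated potential $1_{(-\infty,x)}u(t)$. By \eqref{trace} and \eqref{vague},
$$\liminf_{t\to+\infty}\int_{-\infty}^x|u(t)|^2\ge\nu_{A_-}(\overline{\C_+})=\bar\nu((\xi_*,\infty)).$$
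In the same way $\liminf\int_x^\infty|u(t)|^2\ge\bar\nu((-\infty,\xi_*))$. The two integrals add up to $\bar\nu(\R)$, so both converge to these values. The lemma follows.

\divider{Step 3. Proof of Lemma \ref{conc}.}

Choose $J$ with $4\sum_{j>J}k_j\Im z_j<\eps^2/2$. For $j\le J$ and $1\le l\le k_j$, apply Lemma \ref{locate} to $v(t_n)$, obtaining points $x_n^{j,l}$. Pass to a subsequence so that the difference of any two of these sequences either converges or tends to infinity, and so that Lemma \ref{jost}(c) applies along each of them. Group together those sequences whose differences converge. Each group has one $c_-$ and, up to translation, one weak limit $\phi$.

For each $j\le J$, the intervals $(\ord c_-,\ \ord c_-+\ord a[\phi]]$ of the various groups cover $\{1,\dots,k_j\}$. So the orders of the functions $a[\phi]$ at $z_j$ add up to at least $k_j$. By \eqref{trace},
$$\sum_{\rm groups}\|\phi\|_2^2\ge4\sum_{j\le J}k_j\Im z_j>\|v(0)\|_2^2-\eps^2/2.$$
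Let $U_n$ be a neighbourhood of large fixed radius of the points $x_n^{j,l}$. Weak lower semicontinuity of the norm completes the proof.

\divider{Step 4. Proof of Lemma \ref{model}.}

By Fatou's theorem and Lemma \ref{jost}(b), at almost every $\xi_0$ the matrix $M^0$ has a non-tangential limit with unit columns and with determinant $a_0$, where $|a_0|=e^{-\rho(\xi_0)}>0$. Fix such a point, and suppose that $q_{t_n,\xi_0}\rightharpoonup q$.

\divider{Step 4(a). The limiting matrix.}

Put $t=t_n$, $x=-4t\xi_0+\sqrt t\,y$ and $z=\xi_0+\zeta/\sqrt t$. Then
$$\theta=\xi_0x+2t\xi_0^2+\vartheta,\qquad\vartheta:=y\zeta+2\zeta^2.$$
Define $\mathcal E_n(y,\zeta)=e^{i\xi_0x\sigma_3}E(t,x,z)$ and $N_n(y,\zeta)=e^{i\xi_0x\sigma_3}M(t,x,z)e^{-i\xi_0x\sigma_3}$. By Lemma \ref{entire},
$$N_n=\mathcal E_nM^0(z)e^{i(2t\xi_0^2+\vartheta)\sigma_3},$$
and $\mathcal E_n$ solves the first equation in \eqref{lax} in the variables $(y,\zeta)$, with potential $q_{t,\xi_0}$.

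Apply \eqref{poisson} to $a$ with $z_*=\xi_0+2iK/\sqrt t$, for each fixed $K$. It shows that $\log|a(z)|$ is bounded in $L^1$ on bounded sets of $\zeta\in\C_+$. By \eqref{E-bound}, the $\mathcal E_n(0,\cdot)$ form a normal family on $\C$. Using the equation in $y$, we obtain along a subsequence $\mathcal E_n\to\mathcal E$ and
$$N_n\to N=\mathcal ECe^{i\vartheta\sigma_3}.$$
Here $C$ is a constant matrix with unit columns and determinant $a_0$. The columns of $N$ are Schur functions of $\zeta$. The matrix $\mathcal E$ is entire in $\zeta$, obeys $\mathcal E(\bar\zeta)^*=\mathcal E(\zeta)^{-1}$ and $\det\mathcal E=1$, and solves
$$\mathcal E_y=(-i\zeta\sigma_3+Q)\mathcal E,\qquad Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix}.$$

\divider{Step 4(b). The shape of $q$.}

The matrix $\Lambda:=\mathcal E_\zeta\mathcal E^{-1}$ is entire and traceless, and $\Lambda(\bar\zeta)^*=-\Lambda(\zeta)$. On $\C_+$,
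\begin{equation}\label{Lambda}
\Lambda=N_\zeta N^{-1}-i(y+4\zeta)N\sigma_3N^{-1}.
\end{equation}
Hence $|\Lambda|\lesssim1+|\zeta|+|\Im\zeta|^{-1}$ off the real axis. The mean value inequality for $\log|\Lambda|$ removes the last term, so $\Lambda$ is a polynomial in $\zeta$ of degree at most one.

The equation $\partial_yN_{21}=2i\zeta N_{21}-\bar qN_{11}$ and the bound on $N$ show that $N_{21}(y,i\kappa)\to0$ as $\kappa\to\infty$, for $|y|<1$. Likewise $N_{12}(y,i\kappa)\to0$. So \eqref{Lambda} gives $\Lambda=-4i\zeta\sigma_3+\Lambda_0(y)$. We now compare powers of $\zeta$ in the identity
$$\Lambda_y=-i\sigma_3+[-i\zeta\sigma_3+Q,\Lambda].$$
The terms of degree one give $\Lambda_0=4Q+d(y)\sigma_3$. The constant terms give
\begin{equation}\label{q-ode}
d'=-i,\qquad2q'=-d\,q.
\end{equation}

Now set $y=0$, and write $q_0=q(0)$, $d_0=d(0)$. By \eqref{Lambda},
$$\partial_\zeta N_{11}=d_0N_{11}+4q_0N_{21},\qquad\partial_\zeta N_{21}=(8i\zeta-d_0)N_{21}-4\bar q_0N_{11}.$$
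Let $\zeta\to\infty$ in a closed subsector of $\C_+$, where $N_\zeta=O(|\zeta|^{-1})$. The second equation gives $N_{21}=\bar q_0N_{11}/(2i\zeta)+O(|\zeta|^{-2})$. Thus $N_{11}N_{22}\to a_0$, and $N_{11}$ is bounded below. The first equation becomes
$$\frac{\partial_\zeta N_{11}}{N_{11}}=d_0-\frac{2i|q_0|^2}\zeta+O(|\zeta|^{-2}).$$
The left-hand side tends to zero, so $d_0=0$. By \eqref{q-ode}, $q(y)=q_0e^{iy^2/4}$.

\divider{Step 4(c). The amplitude of $q$.}

Integrating the last equation, we find a constant $c>0$ such that, along each ray $\arg\zeta=\varphi\in(0,\pi)$,
$$|N_{11}|\to ce^{2|q_0|^2\varphi},\qquad|N_{22}|\to|a_0|c^{-1}e^{-2|q_0|^2\varphi}.$$
The off-diagonal entries tend to zero; for $N_{12}$ this follows from the second column of \eqref{Lambda}. Both limits above are at most $1$, so
\begin{equation}\label{lower}
c\ge|a_0|,\qquad ce^{2\pi|q_0|^2}\le1.
\end{equation}

For the opposite inequalities we repeat Step 2 of Section \ref{main-sec}. Let $N_\pm$ be the columns of $N$, ordered as in $M$. As in \eqref{key},
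$$a_0\mathcal E=e^{-i\vartheta}N_-\hat r_++e^{i\vartheta}N_+\hat r_-,$$
where the $\hat r_\pm$ are constant unit rows. So $\|e^{i\vartheta}\mathcal E\|\le2/|a_0|$ in the first quadrant, while $\|e^{i\vartheta}\mathcal E\|=1$ on the positive axis. The two-constants theorem gives $\|e^{i\vartheta}\mathcal E\|\le(2/|a_0|)^{2\varphi/\pi}$. Letting $\zeta\to\infty$ along the ray, and then $\varphi\to0$, we obtain $c\le|a_0|$. The same argument for $e^{-i\vartheta}\mathcal E$ in the second quadrant gives $|a_0|c^{-1}e^{-2\pi|q_0|^2}\le|a_0|$.

Together with \eqref{lower}, these bounds show that $|a_0|=e^{-2\pi|q_0|^2}$. That is, $|q_0|=\alpha(\xi_0)$. This proves Lemma \ref{model}, and with it Theorem \ref{radiation}.

\section{Proof of Theorem \ref{singular}}

We may assume that $\mu\neq0$. Let $F(z)=\exp(\frac i\pi\int\frac{d\mu(\xi)}{\xi-z})$. Since $\mu$ is singular, $F$ is an inner function. Choose finite sets $Z_n\subset\C_+$, all contained in one bounded set, such that
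$$\max_{\zeta\in Z_n}\Im\zeta\to0,\qquad2\pi\sum_{\zeta\in Z_n}(\Im\zeta)\,\delta_{\Re\zeta}\to\mu\ \hbox{ weakly}.$$
Since $\log b_\zeta(z)=2i\Im\zeta/(\Re\zeta-z)+O((\Im\zeta)^2)$, the products $B_n=\prod_{\zeta\in Z_n}b_\zeta$ converge to $F$.

Let $v_n$ be the $N$-soliton with eigenvalues $Z_n$ and with every $\lambda_l=1$. For each $s$, one fixed rescaling makes $\mathcal N(v_n)\le\delta$ for all $n$. So by Lemma \ref{bounds} the $v_n$ are bounded in every $H^s$. A subsequence has a weak limit $u_0\in\bigcap_sH^s$, and Lemma \ref{jost}(c) gives $F=c_-a[u_0]c_+$.

At $x=0$ the vector $m_-[v_n]-m_+[v_n]$ vanishes on $Z_n$, so its norm is at most $2|B_n|$. Hence
$$|B_n|=|\det(m_--m_+,m_\pm)|\le2|B_n||m_\pm|.$$
Thus $|m_\pm[v_n](0,\cdot)|\ge1/2$, and in the limit $|c_\pm|\ge1/2$. The functions $c_\pm$ are inner, because they divide $F$. An inner function which is bounded below is constant. So $c_\pm=1$ and $a[u_0]=F$, as required.

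\begin{thebibliography}{99}

\bibitem{bkv} R. Badreddine, R. Killip, M. Vi\c san, \emph{Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$}, arXiv:2606.12951.

\bibitem{blm} D. Bilman, L. Ling, P. D. Miller, \emph{Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy}, Duke Math. J. 169 (2020).

\bibitem{bm1} D. Bilman, P. D. Miller, \emph{A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation}, Comm. Pure Appl. Math. 72 (2019).

\bibitem{bm2} D. Bilman, P. D. Miller, \emph{General rogue waves of infinite order: exact properties, asymptotic behavior, and effective numerical computation}, arXiv:2408.05390.

\bibitem{bjm} M. Borghese, R. Jenkins, K. D. T.-R. McLaughlin, \emph{Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e C 35 (2018).

\bibitem{chen} X. Chen, \emph{Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS}, arXiv:2608.02534.

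\bibitem{ckstt} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Polynomial upper bounds for the orbital instability of the 1D cubic NLS below the energy norm}, Discrete Contin. Dyn. Syst. 9 (2003).

\bibitem{cp} S. Cuccagna, D. E. Pelinovsky, \emph{The asymptotic stability of solitons in the cubic NLS equation on the line}, Appl. Anal. 93 (2014).

\bibitem{dz} P. Deift, X. Zhou, \emph{Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space}, Comm. Pure Appl. Math. 56 (2003).

\bibitem{ft} L. D. Faddeev, L. A. Takhtajan, \emph{Hamiltonian methods in the theory of solitons}, Springer, 1987.

\bibitem{garnett} J. B. Garnett, \emph{Bounded analytic functions}, Academic Press, 1981.

\bibitem{ggm} L. Gassot, P. G\'erard, P. D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.

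\bibitem{hkv} B. Harrop-Griffiths, R. Killip, M. Vi\c san, \emph{Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$}, Forum Math. Pi 12 (2024); arXiv:2003.05011.

\bibitem{horm} L. H\"ormander, \emph{Notions of convexity}, Birkh\"auser, 1994.

\bibitem{kam} S. Kamvissis, \emph{Long time behavior for the focusing nonlinear Schr\"odinger equation with real spectral singularities}, Comm. Math. Phys. 180 (1996).

\bibitem{kvz} R. Killip, M. Vi\c san, X. Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018).

\bibitem{kt1} H. Koch, D. Tataru, \emph{Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension}, Duke Math. J. 167 (2018); arXiv:1607.02534.

\bibitem{kt2} H. Koch, D. Tataru, \emph{Multisolitons for the cubic NLS in 1-d and their stability}, Publ. Math. IH\'ES 139 (2024); arXiv:2008.13352.

\bibitem{mp} T. Mizumachi, D. Pelinovsky, \emph{B\"acklund transformation and $L^2$-stability of NLS solitons}, Int. Math. Res. Not. (2012).

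\bibitem{shk} S. Shkarin, \emph{Operators commuting with the Volterra operator are not weakly supercyclic}, Integral Equations Operator Theory 68 (2010).

\bibitem{wcf} Z. Wang, M. Chen, E. Fan, \emph{Long time asymptotics for the focusing nonlinear Schr\"odinger equation in the solitonic region with the presence of high-order discrete spectrum}, arXiv:2104.07301.

\bibitem{wein} M. I. Weinstein, \emph{Lyapunov stability of ground states of nonlinear dispersive evolution equations}, Comm. Pure Appl. Math. 39 (1986).

\bibitem{zs} V. E. Zakharov, A. B. Shabat, \emph{Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media}, Soviet Physics JETP 34 (1972).

\bibitem{zhou} X. Zhou, \emph{Direct and inverse scattering transforms with arbitrary spectral singularities}, Comm. Pure Appl. Math. 42 (1989).

\end{thebibliography}

\end{document}
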